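\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Sharp decay of Morrey extremals and the best constant in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We determine the behavior at infinity of extremals of Morrey's inequality for all $p>n\geq2$. A normalized extremal is asymptotic to a positive multiple of the singular homogeneous $p$-harmonic function of the half-space, and the second term of its expansion never vanishes. For $n\geq 3$ the decay exponent is strictly larger than the planar one. We bound it explicitly from both sides and show that it is not given by an algebraic formula when $n$ is odd. For $n=2$ we find the extremal explicitly, and with it the best constant in Morrey's inequality.
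\end{abstract}

\noindent Keywords: Morrey's inequality, sharp constant, asymptotic expansion, $p$-Laplace equation

\noindent\textit{2020 Mathematics Subject Classification: 35J92, 35B40, 46E35}

\section{Introduction}
Let $p>n\geq 2$, and let $C(p,n)$ be the best constant in Morrey's inequality
\begin{equation}\label{eq:morrey}
\sup_{x\neq y}\frac{|u(x)-u(y)|}{|x-y|^{1-\frac np}}\leq C(p,n)\,\|\nabla u\|_{L^p(\R^n)}.
\end{equation}
Hynd and Seuffert \cite{HS} showed that equality holds for some nonconstant function, and that this extremal is unique up to similarities of $\R^n$ and affine changes of $u$. It can be normalized so that, with $H=\{x_n>0\}$,
\begin{enumerate}
\item $u(\pm e_n)=\pm1$, and the supremum in \eqref{eq:morrey} is attained at the pair $\pm e_n$,
\item $-\Delta_pu=c(\delta_{e_n}-\delta_{-e_n})$ in $\R^n$ for some $c>0$,
\item $u$ is odd in $x_n$, symmetric about the $x_n$-axis, and $0<u\leq1$ in $H$,
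\item $u$ is real analytic and $\nabla u\neq0$ in $\R^n\setminus\{\pm e_n\}$.
\end{enumerate}
Here $\Delta_pu=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$. From now on $u$ denotes this function. It decays at infinity like some power of $|x|$ by \cite{HS2}. Hynd, Larson and Lindgren \cite{HLL} made the power explicit: $u=O(|x|^{-\alpha})$ for every $\alpha<b\big(\frac1{p-1}\big)$, where
$$
b(t)=\frac{2t-1}3+\sqrt{\Big(\frac{2t-1}3\Big)^2+\frac13}\,.
$$
The function $b$ increases from $b(0)=\frac13$ to $b(1)=1$.

The aim of this paper is to find the exact decay. There is a unique $\beta=\beta(p,n)>0$ for which $H$ carries a positive $p$-harmonic function $U$ that is homogeneous of degree $-\beta$ and vanishes on $\partial H\setminus\{0\}$; see Section \ref{sec:prel}. We normalize $U(e_n)=1$ and extend $U$ to be odd in $x_n$.

\begin{Theorem}\label{teo:main}
Let $p>n\geq2$. There are constants $A>0$, $\gamma>1$, $\delta>0$, and a smooth function $Z$ on $\R^n\setminus\{0\}$, homogeneous of degree $-\beta-\gamma$ and with $Z(e_n)>0$, such that
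$$
|u-AU-Z|+|x|\,|\nabla(u-AU-Z)|=O\big(|x|^{-\beta-\gamma-\delta}\big)\qquad\text{as }|x|\to\infty .
$$
The number $\beta+\gamma$ is the second exponent $\mu_2$ of the linearized equation in Section \ref{sec:lin}.
\end{Theorem}

Thus the decay rate $\beta$ and the order of the error in $u\approx AU$ are both optimal.

\begin{Corollary}\label{cor:main}
There is $C$, depending only on $p$ and $n$, such that
$$
\frac1C\leq\frac{(1+|x|)^{\beta+1}u(x)}{x_n}\leq C\quad\text{for }x_n\neq0,\qquad
\frac1C\leq|x|^{\beta+1}|\nabla u(x)|\leq C\quad\text{for }|x|\geq2 .
$$
\end{Corollary}

It is known that $\beta(p,2)=b\big(\frac1{p-1}\big)$ \cite{Aro}. In the plane, therefore, the endpoint excluded in \cite{HLL} is attained and cannot be passed. In higher dimensions the decay is faster.

\begin{Theorem}\label{teo:exp}
Let $p>n\geq3$.
\begin{enumerate}
\item[(i)] We have
$$
b\Big(\frac{n-1}{p-1}\Big)<\beta(p,n)<b\Big(\frac{3n-5}{p+2n-5}\Big).
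$$
\item[(ii)] If $n$ is odd, there is no nonzero polynomial $\Pi$ with algebraic coefficients such that $\Pi(p,\beta(p,n))=0$ for all $p>n$.
\end{enumerate}
\end{Theorem}

In the plane everything can be computed. For $l\geq0$ let $\lambda_l$ be the nonnegative root of $\lambda(\lambda+p-2)=(p-1)l^2$, and put
\begin{equation}\label{eq:P}
\nu_l=\lambda_l+p-2=\frac{p-2}2+\sqrt{\frac{(p-2)^2}4+(p-1)l^2},\qquad
P(\sigma)=\prod_{j=1}^\infty\frac{1+\sigma/\nu_{j-1/2}}{1+\sigma/\nu_j}.
\end{equation}

\begin{Theorem}\label{teo:plane}
Let $p>n=2$. The extremal is given in parametric form by \eqref{eq:def} and \eqref{eq:ident} below, and the best constant in \eqref{eq:morrey} satisfies
$$
C(p,2)^{-p}=\pi\Big(\frac{p-2}{p-1}\Big)^{p-1}P(2-p)\,P(1)^{p-2}.
$$
The constants in Theorem \ref{teo:main} are
$$
\gamma=\frac{\lambda_{3/2}-\lambda_{1/2}}{1-\lambda_{1/2}},\qquad A=a\Big(\frac{a\beta}d\Big)^\beta,\quad\text{where }\ a=\frac{4(p-2)P(\lambda_{1/2})}{\pi\sqrt{p^2-3p+3}},\quad d=\frac{p-2}{p-1}P(1).
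$$
\end{Theorem}

\begin{Remark}
\begin{enumerate}
\item Evaluating the products numerically gives, for instance, $C(4,2)\approx1.278$.
\item The bounds in Theorem \ref{teo:exp}(i) coincide when $n=2$, and they have a common limit as $p\to n$ and as $p\to\infty$.
\item For $n\geq3$ we do not compute $A$ or $C(p,n)$. We do not know whether Theorem \ref{teo:exp}(ii) holds for even $n\geq4$.
\end{enumerate}
\end{Remark}

\subsection{Known results}
The closest earlier work is \cite{HLL}, where Aronsson's planar solutions \cite{Aro} serve as barriers in every dimension. The problem of finding $C(p,n)$ and the extremals for $n\geq2$ is described as unsolved in \cite{HS}.

Homogeneous $p$-harmonic functions in cones were constructed by Tolksdorf \cite{Tol} and by Porretta and V\'eron \cite{PV}. The exponent $\beta(p,n)$ also governs the $p$-harmonic measure of small boundary balls; see \cite{DS,LMTW,Llo}. Llorente, Manfredi, Troy and Wu \cite{LMTW} proved that $\frac{n-1}{p-1}\leq\beta\leq\frac{p+n-3}{2p-3}$ for $p\geq n$. Theorem \ref{teo:exp} improves their lower bound for all $p>n$, and their upper bound for large $p$.

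Several of our tools are classical. Finding a leading term by comparison with a homogeneous solution is a standard technique, used for example in \cite{Tol,KV,BGV}. The argument in Section \ref{sec:pert} is in the manner of Agmon and Nirenberg \cite{AN}, and the second term is identified by a count of nodal domains in the spirit of Courant. The hodograph transform linearizes the planar $p$-Laplace equation, see \cite{IM}. It has been combined with the Wiener--Hopf method for other boundary value problems, arising in the mechanics of power-law materials \cite{Ama,AC}.

\subsection{Plan of the paper}
Section \ref{sec:prel} collects the facts we use. In Section \ref{sec:sep} we study $U$ and the equation linearized at $U$, and prove Theorem \ref{teo:exp}. Section \ref{sec:pert} treats perturbations of the linearized equation. Theorem \ref{teo:main} and its corollary are proved in Section \ref{sec:main}, and Theorem \ref{teo:plane} in Section \ref{sec:plane}.

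\section{Preliminaries}\label{sec:prel}
We write $r=|x|$ and let $\phi$ be the angle between $x$ and $e_n$. Constants $c$ and $C$ may change from line to line. We set
$$
\mathbf a(\xi)=I+(p-2)\frac{\xi\otimes\xi}{|\xi|^2},\qquad\text{so that}\qquad\Delta_pw=|\nabla w|^{p-2}\,\mathbf a(\nabla w):D^2w .
$$
We use freely the comparison principle, Hopf's lemma and the interior $C^{1,\alpha}$ estimate for the $p$-Laplacian. We also use that a $p$-harmonic function is real analytic where its gradient does not vanish. The comparison principle extends to unbounded open sets if both functions tend to zero at infinity, as one sees by adding a small constant to one of them. Recall that $u\to0$ at infinity \cite{HS2,HLL}.

The following is Theorem 1.2 in \cite{LMTW}; see also \cite{PV}.

\begin{Theorem}\label{teo:U}
There are a unique $\beta>0$ and a decreasing function $f\in C^2[0,\frac\pi2]$ with $f(0)=1$, $f'(0)=0$, $f(\frac\pi2)=0$ and $f'(\frac\pi2)<0$, such that $U=r^{-\beta}f(\phi)$ is positive and $p$-harmonic in $H$.
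\end{Theorem}

The odd extension of $U$ is $p$-harmonic in $\R^n\setminus\{0\}$ and has no critical points, so it is real analytic there. In $H$ it is comparable to $x_nr^{-\beta-1}$. The function $f$ solves
\begin{equation}\label{eq:f}
f''+(n-2)\cot\phi\,f'+(p-2)\frac{(f')^2(f''+\beta^2f)}{\beta^2f^2+(f')^2}+\beta\big((p-1)\beta+p-n\big)f=0 .
\end{equation}

\section{Solutions in the half-space by separation of variables}\label{sec:sep}
Define smooth functions $\varrho>0$ and $\psi$ on $[0,\frac\pi2]$ by
$$
(\beta f,-f')=\varrho\,(\cos\psi,\sin\psi),\qquad 0\leq\psi\leq\tfrac\pi2 .
$$
Then $\psi(0)=0$, $\psi(\frac\pi2)=\frac\pi2$ and $\nabla U=-r^{-\beta-1}\varrho\,(\cos\psi\,e_r+\sin\psi\,e_\phi)$. Substituting $f'=-\beta f\tan\psi$ in \eqref{eq:f} gives
\begin{equation}\label{eq:psi}
\mathcal B[\psi]:=\big(1+(p-2)\sin^2\psi\big)\psi'-(p-n)\cos^2\psi+(n-2)\cot\phi\,\sin\psi\cos\psi=(p-1)\beta .
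\end{equation}

\subsection{The exponent}
\begin{Lemma}\label{lem:avg}
Let $\chi\in C^1[0,\frac\pi2]$ satisfy $\chi(0)=0$ and $\chi(\frac\pi2)=\frac\pi2$. Then $(p-1)\beta$ is an average of $\mathcal B[\chi]$ over $(0,\frac\pi2)$ with respect to a positive weight.
\end{Lemma}
\begin{proof}
Put $D=\int_\psi^\chi(1+(p-2)\sin^2t)\,dt$. Taking difference quotients, we can write
$$
\mathcal B[\chi]-\mathcal B[\psi]=D'+\big(k_0+(n-2)k_1\cot\phi\big)D
$$
with $k_0,k_1$ continuous on $[0,\frac\pi2]$ and $k_1(0)=1$. The integrating factor
$$
E(\phi)=\exp\Big(-\int_\phi^{\pi/2}\big(k_0(t)+(n-2)k_1(t)\cot t\big)\,dt\Big)
$$
is therefore positive and bounded. Since $D$ vanishes at both endpoints, $\int_0^{\pi/2}E\,(\mathcal B[\chi]-\mathcal B[\psi])\,d\phi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:exp}]
Write $m=n-2$ and $\e=p-n$.

(i) Let $0<t<1$, $b=b(t)$ and $q=\frac{2b}{1+b}\in(\frac12,1)$. The identity $3b^2+(2-4t)b=1$ gives
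$$
k:=\frac1t-1=\frac{1-q^2}{2q-1}.
$$
We test with the angle of Aronsson's solution for the exponent $1+1/t$, that is, we define $\chi$ by $\phi=2\arctan(q\tan\chi)-\chi$. Let $X=\tan^2\chi$, $D_1=2q-1+q(2-q)X$ and $D_2=2q-1+q^2X$. Differentiation and the addition formula for the tangent give
$$
\chi'=\frac{1+q^2X}{D_1},\qquad R:=\frac{\tan\chi}{\tan\phi}=\frac{1+q(2-q)X}{D_2}.
$$
In particular $\chi$ is admissible in Lemma \ref{lem:avg}, and
\begin{equation}\label{eq:chi}
\chi'-b=\frac{2(1-q^2)}{(2-q)D_1}=\frac{k(1+b)\cos^2\chi}{1+k\sin^2\chi},\qquad (R-\chi')\cos^2\chi=\frac{4q^2(1-q)X}{D_1D_2}.
\end{equation}
Since $q^2X<D_2$ and $2-q<1+q$, it follows that
\begin{equation}\label{eq:R}
0<(R-\chi')\cos^2\chi<2(\chi'-b)\qquad\text{on }(0,\tfrac\pi2).
\end{equation}
Using $p-2=m+\e$ and then \eqref{eq:chi}, we find
\begin{align*}
\mathcal B[\chi]-(p-1)b&=(1+m+\e\sin^2\chi)(\chi'-b)-\e(1+b)\cos^2\chi+m(R-\chi')\cos^2\chi\\
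&=\Big(1+m-\frac\e k\Big)(\chi'-b)+m(R-\chi')\cos^2\chi .
\end{align*}
By \eqref{eq:R}, this is positive if $k=\e/(1+m)$ and negative if $k=\e/(1+3m)$. These choices correspond to $t=\frac{n-1}{p-1}$ and $t=\frac{3n-5}{p+2n-5}$, so Lemma \ref{lem:avg} gives (i).

(ii) We first show that, as $\e\downarrow0$,
\begin{equation}\label{eq:slope}
\beta(n+\e,n)=1-2I_n\e+O(\e^2),\qquad
I_n=\frac{\int_0^1\frac{y^2}{1+my^2}(1-y^2)^{\frac{n-3}2}\,dy}{\int_0^1(1-y^2)^{\frac{n-3}2}\,dy}.
\end{equation}
Let $E=\sin^m\phi\,(1+m\sin^2\phi)^{-m/2}$ and
$$
\xi(\phi)=\frac2{E(\phi)}\int_0^\phi\frac{E(t)\big(\cos^2t-(n-1)I_n\big)}{1+m\sin^2t}\,dt .
$$
Then $\xi\in C^1[0,\frac\pi2]$, $\xi(0)=0$ and
$$
(1+m\sin^2\phi)\,\xi'+m\cot\phi\,\xi=2\cos^2\phi-2(n-1)I_n .
$$
Under the substitution $y=\cos t\,(1+m\sin^2t)^{-1/2}$ we have $\cos^2t=(n-1)y^2/(1+my^2)$, and $E\,dt/(1+m\sin^2t)$ becomes a constant multiple of $(1-y^2)^{(n-3)/2}dy$. Hence $\xi(\frac\pi2)=0$. Taylor expansion gives, uniformly in $\phi$,
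\begin{align*}
\mathcal B[\phi+\e\xi]&=n-1+\e\big((1+m\sin^2\phi)\xi'+m\cot\phi\,\xi+1-2\cos^2\phi\big)+O(\e^2)\\
&=(p-1)(1-2I_n\e)+O(\e^2),
\end{align*}
and \eqref{eq:slope} follows from Lemma \ref{lem:avg}.

Suppose that $\Pi$ exists, and let $\Pi_0$ be the homogeneous part of lowest degree of $\Pi(n+X,1+Y)$. By \eqref{eq:slope}, $\Pi_0(1,-2I_n)=0$, so $I_n$ is algebraic. But for odd $n$, polynomial division shows that
$$
I_n=q_1+q_2\frac{\arctan\sqrt m}{\sqrt m}
$$
with $q_1,q_2$ rational and $q_2\neq0$. Since $e^{2i\arctan\sqrt m}$ is algebraic, Lindemann's theorem shows that $\arctan\sqrt m$ is transcendental. This is a contradiction.
\end{proof}

\subsection{The linearized equation}\label{sec:lin}
The linearization of $\Delta_p$ at $U$ is
$$
Lw=\operatorname{div}\big(|\nabla U|^{p-2}\mathbf a(\nabla U)\nabla w\big).
$$
A change of the radial variable removes its mixed derivatives. Put $\alpha=1+(p-2)\sin^2\psi$ and $\kappa=(p-2)\beta+p-n>0$, and define
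$$
g(\phi)=(p-2)\int_0^\phi\frac{\sin\psi\cos\psi}\alpha,\qquad m_0=\frac{p-1}\alpha\,e^{-\kappa g}\varrho^{p-2},\qquad m_1=\alpha\, e^{-\kappa g}\varrho^{p-2}.
$$
By the symmetries of $U$, these extend to smooth functions on $S^{n-1}$ that are even in $x_n$. For axially symmetric $w$, write $w(x)=W(\tau,\phi)$ with $\tau=\log r-g(\phi)$. Completing the square, we get
$$
r^2\,\mathbf a(\nabla U)\nabla w\cdot\nabla w=\frac{p-1}\alpha(rw_r)^2+\alpha\,(w_\phi+g'rw_r)^2=\frac{p-1}\alpha W_\tau^2+\alpha W_\phi^2 .
$$
So the energy associated with $L$ is $\iint e^{-\kappa\tau}(m_0W_\tau^2+m_1W_\phi^2)\,dS\,d\tau$, and
\begin{equation}\label{eq:L}
Lw=r^{-n}e^{-\kappa\tau}m_0\,(W_{\tau\tau}-\kappa W_\tau-TW),\qquad T=-m_0^{-1}\operatorname{div}_{S^{n-1}}(m_1\nabla_{S^{n-1}}\,\cdot\,).
\end{equation}

Let $\mathcal H$ consist of the functions in $L^2(S^{n-1},m_0\,dS)$ that are axially symmetric and odd in $x_n$. On $\mathcal H$ the operator $T$ is positive and self-adjoint with compact resolvent. By Sturm--Liouville theory its eigenvalues are simple. We write them as $\mu_k(\mu_k+\kappa)$ with $0<\mu_1<\mu_2<\dots$. The eigenfunction $\eta_k$, normalized by $\eta_k(0)=1$, has exactly $k-1$ zeros in $(0,\frac\pi2)$ and changes sign at each. The functions $e^{-\mu_k\tau}\eta_k$ solve $Lw=0$ and are homogeneous of degree $-\mu_k$.

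\begin{Lemma}\label{lem:gap}
We have $\mu_1=\beta$ and $\mu_2>\beta+1$.
\end{Lemma}
\begin{proof}
The first claim holds because $LU=(p-1)\Delta_pU=0$ and $U>0$ in $H$. Next, $L(\partial_nU)=0$ and $\partial_nU=e^{-(\beta+1)\tau}\zeta$, where $\zeta=-e^{-(\beta+1)g}\varrho\cos(\phi+\psi)$. Thus $T\zeta=(\beta+1)(\beta+1+\kappa)\zeta$. At any point where $\phi+\psi=\frac\pi2$, equation \eqref{eq:psi} gives
$$
\alpha(1+\psi')=(p-1)\beta+1+p-n>0 .
$$
Hence $\zeta$ has exactly one zero $\phi_0$ in $[0,\frac\pi2]$, and it is interior.

Let $\phi_2$ be the zero of $\eta_2$ in $(0,\frac\pi2)$. Take $D=\{\phi<\phi_2\}\subset S^{n-1}$ if $\phi_2<\phi_0$, and $D=\{\phi_2<\phi<\frac\pi2\}$ otherwise. Neither $\eta_2$ nor $\zeta$ vanishes in $D$. On $\partial D$ we have $\eta_2=0$ and $\zeta\not\equiv0$. With $\mathbf n$ the outer normal, Green's formula gives
$$
\big(\mu_2(\mu_2+\kappa)-(\beta+1)(\beta+1+\kappa)\big)\int_Dm_0|\eta_2\zeta|=-\int_{\partial D}m_1|\zeta|\,\partial_{\mathbf n}|\eta_2|>0 .\qedhere
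$$
\end{proof}

\section{Small perturbations preserve the exponents}\label{sec:pert}
In this section $\nabla$ is the gradient on the cylinder $\R\times S^{n-1}$, and $\|\cdot\|$ is the norm of $\mathcal H$.

\begin{prop}\label{prop:pert}
Let $W$ be smooth on $[\tau_0,\infty)\times S^{n-1}$, with $W(\tau,\cdot)\in\mathcal H$. Suppose that $W$ and $\nabla W$ are bounded and that, for some $\delta_0>0$,
\begin{equation}\label{eq:pert}
|W_{\tau\tau}-\kappa W_\tau-TW|\leq Ce^{-\delta_0\tau}|\nabla W| .
\end{equation}
Then either $W=0$ for all large $\tau$, or there are $k\geq1$, $c_*\neq0$ and $\delta>0$ such that $E=W-c_*e^{-\mu_k\tau}\eta_k$ satisfies $|E|+|\nabla E|=O(e^{-(\mu_k+\delta)\tau})$.
\end{prop}
\begin{proof}
The operator $\Lambda=(T+\kappa^2/4)^{1/2}$ has eigenvalues $\ell_k=\mu_k+\kappa/2$, and $\|\Lambda\cdot\|$ is equivalent to the $H^1$ norm. Put
$$
V=e^{-\kappa\tau/2}W,\qquad G=V''-\Lambda^2V,\qquad X=\Lambda V+V',\qquad Y=\Lambda V-V' .
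$$
Then $X$ and $Y$ are $O(e^{-\kappa\tau/2})$ in $\mathcal H$, and
\begin{equation}\label{eq:XY}
X'=\Lambda X+G,\qquad Y'=-\Lambda Y-G,\qquad 2\|G\|\leq\e(\tau)\big(\|X\|+\|Y\|\big),
\end{equation}
where $\e(\tau)=Ce^{-\delta_0\tau}$. We consider only $\tau$ so large that $\e(\tau)\leq\ell_1$. Then
$$
\tfrac12\big(\|X\|^2-\|Y\|^2\big)'=\langle\Lambda X,X\rangle+\langle\Lambda Y,Y\rangle+\langle G,X+Y\rangle\geq0 .
$$
Since $X,Y\to0$, we get $\|X\|\leq\|Y\|$. Therefore $\|G\|\leq\e\|Y\|$, and $\|Y\|$ is nonincreasing. If $Y$ vanishes at some $\tau$, then $X=Y=0$ from there on, which is the first alternative.

Otherwise, the quotient $N=\langle\Lambda Y,Y\rangle/\|Y\|^2$ satisfies
$$
N'=\frac{-2\|(\Lambda-N)Y\|^2-2\langle(\Lambda-N)Y,G\rangle}{\|Y\|^2}\leq\frac{\e^2}2 .
$$
So $N$ is bounded, and $(\log\|Y\|)'\geq-N-\e$ is bounded below. Hence
$$
\ell=\sup\{s:\|Y\|=O(e^{-s\tau})\}
$$
is finite and positive. Choose $0<\delta<\delta_0$ such that $(\ell,\ell+\delta]$ contains no $\ell_k$. Then $\|G\|=O(e^{-(\ell+\delta)\tau})$.

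We now apply variation of constants in \eqref{eq:XY}. We integrate from infinity for $X$ and for the modes of $Y$ with $\ell_k\leq\ell$, and from a fixed point for the remaining part of $Y$. This gives, in $\mathcal H$,
$$
X=O(e^{-(\ell+\delta)\tau}),\qquad Y=\sum_{\ell_k\leq\ell}y_ke^{-\ell_k\tau}\eta_k+O(e^{-(\ell+\delta)\tau}).
$$
By the definition of $\ell$, the coefficients with $\ell_k<\ell$ vanish, and $\ell=\ell_k$ for some $k$ with $y_k\neq0$. As $2\Lambda V=X+Y$, we obtain $\|E\|=O(e^{-(\mu_k+\delta)\tau})$ with $c_*=y_k/(2\ell_k)$. Finally,
$$
|E_{\tau\tau}-\kappa E_\tau-TE|\leq C|\nabla E|+Ce^{-(\mu_k+\delta_0)\tau},
$$
so interior $W^{2,q}$ estimates with $q>n$ give the pointwise bound.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}
We begin with the leading term.

\begin{prop}\label{prop:lead}
There are $A>0$ and $\delta_0>0$ such that $w=u/A-U$ satisfies
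$$
|w|+r|\nabla w|+r^2|D^2w|\leq Cr^{-\beta-\delta_0}\qquad\text{for large }r .
$$
\end{prop}
\begin{proof}
For $R\geq2$ let $m(R)$ and $M(R)$ be the infimum and the supremum of $u/U$ on $H\cap\partial B_R$. They are positive and finite, because both functions are comparable to $x_n$ there. By the comparison principle,
\begin{equation}\label{eq:mM}
m(R)U\leq u\leq M(R)U\qquad\text{in }H\setminus B_R .
\end{equation}
So $m$ is nondecreasing and $M$ is nonincreasing.

Let $u_R(x)=R^\beta u(Rx)$. The functions $z_1=u_R-m(R)U$ and $z_2=M(R)U-u_R$ are nonnegative in $D=H\cap\{1<r<3\}$. For $c>0$,
$$
\mathbf a(\nabla u_R):D^2(u_R-cU)=c\,\big(\mathbf a(c\nabla U)-\mathbf a(\nabla u_R)\big):D^2U,
$$
and $|\mathbf a(\xi)-\mathbf a(\zeta)|\leq C|\xi-\zeta|/|\zeta|$. Hence each $z_i$ is a classical solution in $D$ of a linear equation
\begin{equation}\label{eq:linear}
\mathbf a(\nabla u_R):D^2z+\mathbf b\cdot\nabla z=0,
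\end{equation}
whose ellipticity constants and bound on $|\mathbf b|$ do not depend on $R$.

Since $z_1+z_2=(M(R)-m(R))U$, one of the $z_i$ is at least $2^{-\beta-1}(M(R)-m(R))$ at $2e_n$. The Krylov--Safonov Harnack inequality and the barrier from Hopf's lemma \cite[Corollary 9.25 and Lemma 3.4]{GT} show that this function satisfies
$$
z_i\geq c_0\,(M(R)-m(R))\,U\qquad\text{on }H\cap\partial B_2,
$$
with $c_0\in(0,1)$ independent of $R$. In either case,
$$
M(2R)-m(2R)\leq(1-c_0)\big(M(R)-m(R)\big).
$$
Thus $m$ and $M$ have a common limit $A>0$, and $|u-AU|\leq Cr^{-\beta-\delta_0}$ for some $\delta_0>0$.

In particular $u_R\to AU$ locally uniformly in $\R^n\setminus\{0\}$. By the $C^{1,\alpha}$ estimate the convergence holds in $C^1$. So $|\nabla u_R|$ is locally bounded away from zero for large $R$, and Schauder theory bounds all derivatives of $u_R$ locally uniformly. Then $u_R-AU$ solves an equation \eqref{eq:linear} with uniformly smooth coefficients in $\{1<r<3\}$. Its derivatives on $\partial B_2$ are therefore $O(R^{-\delta_0})$.
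\end{proof}

The next lemma is where we use that $u$ has a single pole in $H$.

\begin{Lemma}\label{lem:nodal}
Let $w=u/A-U$. There are no angles $0<\phi_1<\phi_2<\frac\pi2$ such that, for all large $r$, we have $w<0$ at $\phi=\phi_1$ and $w>0$ at $\phi=\phi_2$.
\end{Lemma}
\begin{proof}
Near the origin we have $u\leq Cx_n$ and $U\geq cx_nr^{-\beta-1}$ in $H$. So $w<0$ in $H\cap B_\rho$ for some $\rho>0$.

Every component of $H\cap\{w>0\}$ contains $e_n$. Indeed, in any other component $u/A$ and $U$ would be $p$-harmonic, equal on the boundary, and tend to zero at infinity, which contradicts the comparison principle. Likewise, every component of $H\cap\{w<0\}$ contains $H\cap B_\rho$. Here we use that $u$ is a supersolution in all of $H$.

Suppose that $\phi_1$ and $\phi_2$ exist. We project paths to the meridian quadrant by $x\mapsto(|x'|,x_n)$, where $x=(x',x_n)$. In a large closed quarter disc we then find two paths. The first runs from the origin to the point of the circular arc with angle $\phi_1$, and $w<0$ along it, apart from its initial point. The second runs from $e_n$ to the point of the arc with angle $\phi_2$, and $w>0$ along it. These paths are disjoint. But their endpoints alternate along the boundary of the quarter disc, so they must meet.
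\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
Let $w$ be as in Proposition \ref{prop:lead}. Expanding $\Delta_p(U+w)=0$ around $U$ gives, for large $r$,
$$
|Lw|\leq C|\nabla U|^{p-3}|\nabla w|\big(|D^2w|+r^{-1}|\nabla w|\big)\leq Cr^{-n-\kappa-\delta_0}\,r|\nabla w| .
$$
By \eqref{eq:L}, the corresponding function $W$ satisfies \eqref{eq:pert}. If $w$ vanished near infinity, analyticity would give $u=AU$ in $H\setminus\{e_n\}$. This is impossible, since $U$ is unbounded. Proposition \ref{prop:pert} therefore yields
$$
W=c_*e^{-\mu_k\tau}\eta_k+O(e^{-(\mu_k+\delta)\tau}),\qquad c_*\neq0,
$$
with the same bound for the gradient of the remainder.

We have $k\geq2$, because $w=O(r^{-\beta-\delta_0})$ and $\mu_1=\beta$. The function $c_*\eta_k$ changes sign $k-1$ times in $(0,\frac\pi2)$, and by Lemma \ref{lem:nodal} it never passes from negative to positive values. Hence $k=2$ and $c_*>0$. The theorem follows with $Z=Ac_*e^{-\mu_2\tau}\eta_2$ and $\gamma=\mu_2-\beta$, and $\gamma>1$ by Lemma \ref{lem:gap}.
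\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The bounds on $u$ follow from \eqref{eq:mM} outside $B_2$. Inside $B_2$ they follow from properties (3) and (4), which give $\partial_nu>0$ on $\partial H$. The bounds on $\nabla u$ follow from Theorem \ref{teo:main} for large $|x|$, and from property (4) on bounded sets.
\end{proof}

\section{The extremal in the plane}\label{sec:plane}
Let $n=2$, identify $\R^2$ with $\mathbb C$, and let $Q=\{x_1>0,\ x_2>0\}$. We construct a dilate of $u$ in $Q$, using as independent variables the numbers $s,\theta$ for which its gradient equals $ie^{s+i\theta}$. They range over the strip $\Sigma=\R\times(0,\pi)$. We split the boundary of $\Sigma$, apart from the point $(0,0)$, into
$$
\Gamma_D=\{\theta=0,\ s<0\},\qquad\Gamma_N=\{\theta=0,\ s>0\}\cup\{\theta=\pi\}.
$$
These sets will correspond to the $x_1$-axis and the $x_2$-axis.

\subsection{The Wiener--Hopf factorization}
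We have $\nu_l=\sqrt{p-1}\,(l+c)+O(1/l)$ with $c=\frac{p-2}{2\sqrt{p-1}}$. So the product \eqref{eq:P} defines a meromorphic function, with zeros at $-\nu_{j-1/2}$ and poles at $-\nu_j$ for $j\geq1$. It is positive on $(-\nu_{1/2},\infty)$, an interval that contains $2-p$.

If the $O(1/l)$ terms are dropped, the product becomes a constant times
$$
\Gamma(c+1+\sigma')/\Gamma(c+\tfrac12+\sigma'),\qquad\sigma'=\sigma/\sqrt{p-1}.
$$
For large $|\sigma|$ in a half-plane $\re\sigma\geq-M$, dropping them changes the $j$th factor by a factor $\exp O(j^{-2})$, uniformly in $\sigma$. Hence
\begin{equation}\label{eq:growth}
|P(\sigma)|\text{ is comparable to }|\sigma|^{1/2}\text{ as }|\sigma|\to\infty\text{ in any half-plane }\re\sigma\geq-M .
\end{equation}

Define $k=k(\sigma)$ by $(p-1)k^2=\sigma(\sigma+p-2)$, and put
$$
K(\sigma,\theta)=\frac{\cos k(\pi-\theta)}{\cos k\pi},\qquad F(\sigma)=\frac{(p-2)P(\sigma)}{\sigma+p-2},\qquad v_0=\pi\,\frac{p-2}{p-1}\,P(2-p).
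$$
Note that $F(0)=1$ and $F(1)=d$. The function $K$ is even in $k$, hence meromorphic in $\sigma$, and its poles lie at $\lambda_{j-1/2}$ and $-\nu_{j-1/2}$. For large $|\im\sigma|$ in any vertical strip,
$$
|K|+|\sigma|^{-1}|K_\theta|\leq Ce^{-\theta|\im\sigma|/\sqrt{p-1}},\qquad0\leq\theta\leq\pi .
$$
For $l>0$ we have
$$
1-\frac{k^2}{l^2}=\Big(1+\frac\sigma{\nu_l}\Big)\Big(1-\frac\sigma{\lambda_l}\Big),\qquad1-\frac\sigma{\lambda_l}=\frac{1+(2-p-\sigma)/\nu_l}{1+(2-p)/\nu_l}.
$$
The product formulas for the sine and the cosine therefore give
$$
K_\theta(\sigma,0)=k\tan k\pi=\frac{\pi k^2P(2-p)}{P(\sigma)P(2-p-\sigma)},
$$
that is,
\begin{equation}\label{eq:WH}
\frac{F(\sigma)}\sigma K_\theta(\sigma,0)=\frac{v_0}{P(2-p-\sigma)}.
\end{equation}

Fix $0<\sigma_0<\lambda_{1/2}$, and note that $\lambda_{1/2}<\lambda_1=1$. With
$$
\mathcal I[\Phi]=\frac1{2\pi i}\int_{\sigma_0-i\infty}^{\sigma_0+i\infty}\Phi(\sigma)\frac{F(\sigma)}\sigma\,d\sigma,
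$$
we define, for $(s,\theta)\in\overline\Sigma$,
\begin{equation}\label{eq:def}
\begin{gathered}
h=\mathcal I\big[e^{\sigma s}K\big],\qquad v=\mathcal I\Big[\frac{e^{(\sigma+p-2)s}K_\theta}{\sigma+p-2}\Big],\\
z=id+ie^{i\theta}\,\mathcal I\Big[e^{(\sigma-1)s}\,\frac{\sigma K+iK_\theta}{\sigma-1}\Big].
\end{gathered}
\end{equation}
By \eqref{eq:growth} the integrands are $O(|\sigma|^{-3/2})$. So these functions are continuous on $\overline\Sigma$, and they are smooth for $\theta>0$. Moreover $h$ and $v$ are real, since $\mathcal I[\Phi]$ is real whenever $\Phi(\bar\sigma)=\overline{\Phi(\sigma)}$. Using $K_{\theta\theta}=-k^2K$ and $(p-1)(\sigma-k^2)=-\sigma(\sigma-1)$, we obtain
\begin{equation}\label{eq:CR}
v_s=e^{(p-2)s}h_\theta,\qquad v_\theta=-\frac{e^{(p-2)s}}{p-1}h_s,\qquad \mathrm dz=ie^{i\theta}\big(e^{-s}\mathrm dh+ie^{-(p-1)s}\mathrm dv\big).
\end{equation}
In particular,
\begin{equation}\label{eq:hod}
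h_{ss}+(p-2)h_s+(p-1)h_{\theta\theta}=0,\qquad v_{ss}-(p-2)v_s+(p-1)v_{\theta\theta}=0 .
\end{equation}

\begin{Lemma}\label{lem:bdry}
The functions $h,v,z$ have the following properties.
\begin{enumerate}
\item[(a)] For $\theta=0$ and $s\leq0$ we have $h=0$ and $\im z=0$. For $\theta=0$ and $s\geq0$ we have $v=v_0$ and $\re z=0$. For $\theta=\pi$ we have $v=0$ and $\re z=0$.
\item[(b)] As $s\to+\infty$, we have $h\to1$ and $z\to id$ uniformly in $\theta$.
\item[(c)] As $s\to-\infty$, uniformly in $\theta$,
\begin{align*}
h&=\sum_{l=\frac12,\frac32}a_le^{\lambda_ls}\sin l\theta+O(e^{\lambda_2s}),\qquad\text{where }a_l=\frac{2(p-2)P(\lambda_l)}{\pi l(\lambda_l+\nu_l)}>0,\\
z&=ie^{i\theta}\sum_{l=\frac12,\frac32}a_le^{(\lambda_l-1)s}\,\frac{\lambda_l\sin l\theta+il\cos l\theta}{\lambda_l-1}+O(e^{(\lambda_2-1)s}).
\end{align*}
\item[(d)] They are smooth up to $\Gamma_D\cup\Gamma_N$. We have $h_s>0$ in $\Sigma\cup\Gamma_N$, $h_\theta=0$ on $\Gamma_N$, and $h_\theta>0$ on $\Gamma_D$.
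\end{enumerate}
\end{Lemma}
\begin{proof}
(a) The claims for $\theta=\pi$ follow from $K_\theta(\sigma,\pi)=0$. Let $\theta=0$, so that $K=1$. For $s\leq0$ we close the contour to the right, where $F$ is holomorphic and $O(|\sigma|^{-1/2})$. This gives $h=0$ and
$$
\im z=d+\frac1{2\pi i}\int\frac{e^{(\sigma-1)s}F(\sigma)}{\sigma-1}\,d\sigma=d-F(1)=0 .
$$
For $s\geq0$ we use \eqref{eq:WH} and close the contour to the left, where $1/P(2-p-\sigma)$ is holomorphic and $O(|\sigma|^{-1/2})$. This gives
\begin{align*}
v&=\frac{v_0}{2\pi i}\int\frac{e^{(\sigma+p-2)s}\,d\sigma}{(\sigma+p-2)P(2-p-\sigma)}=v_0,\\
\re z&=-\frac{v_0}{2\pi i}\int\frac{e^{(\sigma-1)s}\,d\sigma}{(\sigma-1)P(2-p-\sigma)}=0 .
\end{align*}

(b) For $h$, move the contour to $\re\sigma=-\frac{p-2}2$. The only pole crossed is $\sigma=0$, and its residue is $1$. For $z$ it suffices that $\sigma_0<1$.

(c) Move the contour to $\re\sigma=\lambda_2$. At $\sigma=\lambda_l$, with $l=\frac12,\frac32$, the residue of $K$ is $-\sin(l\theta)/(\pi k')$, where $k'=\frac{\lambda_l+\nu_l}{2(p-1)l}$. Since $\lambda_l\nu_l=(p-1)l^2$, we have $F(\lambda_l)/(\pi\lambda_lk')=a_l$. The integrand of $z$ has one more pole, at $\sigma=1$. There $K+iK_\theta=e^{-i\theta}$, so this pole contributes $-iF(1)$ and cancels the term $id$.

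(d) By (a), on each component of $\Gamma_D\cup\Gamma_N$ one of $h$ and $v$ is constant. That function is smooth up to the boundary by \eqref{eq:hod} and reflection, and so are the other two by \eqref{eq:CR}. Also \eqref{eq:CR} gives $h_\theta=0$ on $\Gamma_N$.

By (a)--(c), the maximum principle and Hopf's lemma, $h$ cannot have a negative minimum. Hence $h>0$ in $\Sigma$ and $h_\theta>0$ on $\Gamma_D$. For $t>0$, the function $h(s+t,\theta)-h(s,\theta)$ is nonnegative on $\overline{\Gamma_D}$, has zero normal derivative on $\Gamma_N$, and tends to zero as $s\to\pm\infty$. By the same argument it is nonnegative. So $h_s\geq0$. The strong maximum principle and Hopf's lemma, applied to $h_s$, give $h_s>0$ in $\Sigma\cup\Gamma_N$.
\end{proof}

\subsection{Return to the physical plane}
\begin{Lemma}\label{lem:homeo}
The map $z$ is a homeomorphism of $\overline\Sigma$ onto $\overline Q\setminus\{id\}$, and a diffeomorphism of $\Sigma$ onto $Q$.
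\end{Lemma}
\begin{proof}
By \eqref{eq:CR}, the Jacobian of $z$ in $\Sigma$ is
\begin{equation}\label{eq:jac}
e^{-ps}(h_sv_\theta-h_\theta v_s)=-e^{-2s}\Big(\frac{h_s^2}{p-1}+h_\theta^2\Big)<0 .
\end{equation}
Moreover $z_s=-e^{-s}h_\theta$ on $\Gamma_D$ and $z_s=ie^{i\theta}e^{-s}h_s$ on $\Gamma_N$. By Lemma \ref{lem:bdry}, as $s$ increases, $z(s,0)$ moves strictly monotonically from $+\infty$ to $0$ along the real axis and then up to $id$. Similarly $z(s,\pi)$ moves from $i\infty$ down to $id$. So $z$ maps $\partial\Sigma$ bijectively onto $\partial Q\setminus\{id\}$.

As $s\to-\infty$,
$$
z=\frac{a_{1/2}\,e^{(\lambda_{1/2}-1)s}}{1-\lambda_{1/2}}\Big(e^{i\theta}\big(\tfrac12\cos\tfrac\theta2-i\lambda_{1/2}\sin\tfrac\theta2\big)+o(1)\Big).
$$
Thus $|z|\to\infty$ uniformly in $\theta$. For very negative $s$, the total change of $\arg z$ from $\theta=0$ to $\theta=\pi$ is $\pi-\frac\pi2=\frac\pi2$.

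Let $\zeta\notin\partial Q$, and let $S$ be large. By the above and Lemma \ref{lem:bdry}(b), the image of the boundary of $[-S,S]\times[0,\pi]$ has winding number $-1$ around $\zeta$ if $\zeta\in Q$, and $0$ otherwise. By \eqref{eq:jac}, $\zeta$ has exactly one preimage in the first case and none in the second. Since $z$ is open in $\Sigma$, no point of $\Sigma$ is mapped to $\partial Q$. So $z:\overline\Sigma\to\overline Q\setminus\{id\}$ is a continuous bijection. It is proper by its behavior as $s\to\pm\infty$, and hence a homeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:plane}]
Let $\tilde u=h\circ z^{-1}$ and $\tilde v=v\circ z^{-1}$, and set $\tilde u(id)=1$. Then $\tilde u$ is continuous on $\overline Q$, vanishes on the real axis, and tends to zero at infinity. The last identity in \eqref{eq:CR} says that
$$
\nabla\tilde u=ie^{s+i\theta},\qquad\nabla\tilde v=i|\nabla\tilde u|^{p-2}\nabla\tilde u .
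$$
So $\tilde u$ is $p$-harmonic in $Q$. Its gradient extends continuously to $\overline Q\setminus\{id\}$ and is vertical on the $x_2$-axis. The even extension of $\tilde u$ in $x_1$ is therefore $p$-harmonic in $H\setminus\{id\}$. The comparison principle in $H\setminus\{e_2\}$ gives $u(x)=\tilde u(d\cdot x)$, that is,
\begin{equation}\label{eq:ident}
u\big(z(s,\theta)/d\big)=h(s,\theta)\qquad\text{for }(s,\theta)\in\overline\Sigma .
\end{equation}

Next we compute the energy. By Lemma \ref{lem:bdry}, for $0<t<1$ the level set $\{h=t\}$ is a graph over $\theta\in[0,\pi]$ with both endpoints on $\Gamma_N$. Along it $v$ is strictly monotone, by \eqref{eq:jac}, and runs from $v_0$ to $0$. So $(h,v)$ maps $\Sigma$ bijectively onto $(0,1)\times(0,v_0)$. Since $|\nabla\tilde u|^p=e^{ps}$, formula \eqref{eq:jac} gives
$$
\int_Q|\nabla\tilde u|^p\,dx=\iint_\Sigma|h_sv_\theta-h_\theta v_s|\,ds\,d\theta=v_0 .
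$$
By symmetry and scaling, $\int_{\R^2}|\nabla u|^p\,dx=4v_0d^{p-2}$. By property (1), the left-hand side of \eqref{eq:morrey} equals $2^{2/p}$. Hence $C(p,2)^{-p}=v_0d^{p-2}$, which is the stated formula.

Finally, take $\theta=\pi$ in Lemma \ref{lem:bdry}(c). Write $\lambda=\lambda_{1/2}$, $\beta'=\lambda/(1-\lambda)$ and $E=e^{(\lambda_{3/2}-\lambda)s}$, and note that $a_{1/2}=a$. As $s\to-\infty$,
\begin{align*}
h&=ae^{\lambda s}\Big(1-\frac{a_{3/2}}aE+o(E)\Big),\\
|z|&=a\beta'e^{(\lambda-1)s}\Big(1+\frac{a_{3/2}\lambda_{3/2}}{a\beta'(\lambda_{3/2}-1)}E+o(E)\Big).
\end{align*}
With $t=|z|/d$, it follows from \eqref{eq:ident} that
$$
t^{\beta'}u(te_2)=a\Big(\frac{a\beta'}d\Big)^{\beta'}\Big(1+\frac{a_{3/2}}{a(\lambda_{3/2}-1)}E+o(E)\Big).
$$
Here $E$ is comparable to $t^{-(\lambda_{3/2}-\lambda)/(1-\lambda)}$. Comparing with Theorem \ref{teo:main}, we obtain $\beta=\beta'$ and the stated values of $A$ and $\gamma$.
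\end{proof}

\end{document}
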